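\documentclass[12pt,oneside]{amsart}
\usepackage[top=1.2in,bottom=1.2in,left=1.2in,right=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\g}{\mathfrak{g}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\kk}{\Bbbk}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\ra}{\rightarrow}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sk}{Sk}
\DeclareMathOperator{\ct}{ct}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\PSpec}{P.Spec}
\DeclareMathOperator{\Prim}{Prim}

\newtheorem{definition}{Definition}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
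\newtheorem{remark}{Remark}

\title[The orbit method for quantum nilpotent algebras]{Quantum nilpotent algebras, q-Boson algebras and the orbit method}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a semiclassical limit for every torsion-free quantum nilpotent algebra (CGL extension) over $\CC$, and prove that the prime spectrum of the algebra is homeomorphic to the Poisson prime spectrum of its limit. This proves Goodearl's orbit method conjecture for the whole class, with any number of parameters. In particular, it determines the primitive spectra of q-Boson algebras as topological spaces.
\end{abstract}

\maketitle

\section{Introduction}

The quantized Weyl algebra $W_q(\g)$ comes from M.~Kashiwara's construction of crystal bases \cite{Kas91}, and the q-Boson algebra $B_q(\g)$ is its extension by a torus. Modules on which the annihilation operators act locally nilpotently are completely understood, by the work of T.~Nakashima \cite{Nak04}, A.~Masuoka \cite{Mas09} and X.~Fang \cite{Fan10}. Without such a finiteness condition one cannot expect a list of simple modules. One asks instead for their annihilators and for the inclusions between them. For the enveloping algebra of a nilpotent Lie algebra the answer is the orbit method: by theorems of J.~Dixmier and N.~Conze \cite{Con75}, the primitive spectrum is homeomorphic to the space of coadjoint orbits.

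The quantum counterparts of these enveloping algebras are the quantum nilpotent algebras, also called CGL extensions. They are defined by axioms. Among them are $W_q(\g)$, quantum matrices, quantum Schubert cells, the algebras attached to positive braids in bosonic extensions \cite{Bi26}, and the multiparameter versions of all these. K.~Goodearl and E.~Letzter \cite{GL00} divided their spectra into finitely many strata, each homeomorphic to the spectrum of a Laurent polynomial ring. This does not say how the strata are glued. Following an idea of T.~Hodges and T.~Levasseur \cite{HL93}, Goodearl conjectured \cite[Conjecture 9.1]{Goo10} that a generic quantized coordinate ring is a member of a flat family, and that its prime and primitive spectra are homeomorphic to the Poisson prime and Poisson primitive spectra of the semiclassical limit. The conjecture was proved for quantum affine spaces and toric varieties in \cite{GL09}, for the quantized Weyl algebras of Maltsiniotis by S.-Q.~Oh \cite{Oh15}, and for quantum $SL_3$ by S.~Fryer \cite{Fry15}. For quantum matrices, S.~Launois and C.~Lecoutre \cite{LL14} compared the two spectra stratum by stratum.

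In this article, we will prove the conjecture for all torsion-free quantum nilpotent algebras. For each such $\CC$-algebra $R$ on $N$ generators, we construct a flat family through $R$ whose semiclassical limit is a Poisson structure on $\CC^N$, and a torus-equivariant homeomorphism
$$\Spec R\cong\PSpec\CC[x_1,\dots,x_N].$$
It identifies $\Prim R$ with the space of symplectic cores in $\CC^N$ (Theorem \ref{main}). The inclusions between primes are given by an explicit criterion (Theorem \ref{criterion}), of the form proposed by K.~Brown and Goodearl in \cite{BG15}. The algebra need not be symmetric or come from a Lie algebra, no integral form is assumed, and the parameters may be algebraic numbers.

Our starting point is the rank one case of the structure theorem in \cite{Kas91} and \cite{Fan10}. Each skew derivation in the definition of $R$ is the annihilation operator of a q-Boson pair acting on a localization of $R$. The extremal projector of this pair is an algebra morphism, and it produces a second quantum torus beside the one given by G.~Cauchon's algorithm \cite{Cau03}.

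To be more precise, the main difficulty is to show that nothing degenerates when the parameters are specialized, on any stratum. We prove that two such quantum tori define the same monomial valuations, and deduce from a finiteness argument that all leading coefficients of the transition map are units. This rigidity gives the integral form, and it keeps the strata and their gluing constant in the family. The use of monomial valuations is modelled on the tropicalization of log Calabi--Yau varieties, see \cite{GHK15}.

The article is organized as follows. Section \ref{part1} treats quantum tori and their valuations. In Section \ref{part2}, we study the graded primes of a quantum nilpotent algebra and the valuations centred at them. In Section \ref{part3}, we construct integral forms and semiclassical limits. In Section \ref{part4}, we prove the main theorem and return to q-Boson algebras.

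\section{Quantum tori and valuations}\label{part1}

Let $\Gamma$ be a free abelian group of finite rank, written multiplicatively. Its group algebra $\Lambda=\CC[\Gamma]$ is factorial, with units $\CC^\times\Gamma$; let $\FF$ be its field of fractions. The base field $\kk$ is either $\FF$ or $\CC$. In the second case $\Gamma$ is a subgroup of $\CC^\times$.

Algebras are graded by a lattice $X$. A \emph{character} is a morphism $h:X\ra\Gamma$, and we write $h(f)=h(\deg f)$ for homogeneous $f$. For a graded noetherian domain $A$, let $Q(A)$ be obtained by inverting all nonzero homogeneous elements. A \emph{localization} means a finite succession of right Ore localizations at homogeneous elements. As our rings are noetherian, $\mathfrak aA'$ is an ideal of a localization $A'$ whenever $\mathfrak a$ is an ideal of $A$ \cite[2.1.16]{MR87}.

\subsection{Quantum tori}
A \emph{quantum torus} is a graded algebra $T=\bigoplus_{m\in L}\kk Y^m$, where $L$ is a lattice and the $Y^m$ are homogeneous units with $Y^mY^n\in\Gamma Y^{m+n}$. Its units are the \emph{monomials} $cY^m$, $c\in\kk^\times$. Write $Y^mY^n=\omega(m,n)Y^nY^m$, and let $L^0$ be the radical of $\omega$. We call $T$ \emph{nondegenerate} if the degree is injective on $L^0$. Then the $Y^m$ are separated by the degree and by conjugations, so $T$ is graded-simple. A \emph{torus of} $Q$ is a nondegenerate quantum torus $T$ with $Q(T)=Q$.

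\begin{lemma}\label{laurent}
Let $A[x^{\pm1};h]$ be the skew Laurent extension with $xa=h(a)ax$, where $h(x)\neq1$. Its graded ideals are generated by their intersections with $A$. If $A$ is a nondegenerate quantum torus, so is $A[x^{\pm1};h]$.
\end{lemma}
\begin{proof}
Conjugation by $x$ multiplies an element $ax^j$ of degree $\chi$ by $h(\chi)h(x)^{-j}$. For fixed $\chi$, this scalar determines $j$.
\end{proof}

\subsection{Monomial valuations}
Let $\pi:\kk^\times\ra\ZZ$ be a valuation, possibly zero, which vanishes on $\CC^\times$ and $\Gamma$. Each $\nu\in\Hom(L,\RR)$ gives a valuation
$$v_{\pi,\nu}\Big(\sum c_mY^m\Big)=\min_m\big(\pi(c_m)+\nu(m)\big)$$
of $T$, which extends to $Q(T)$. Its value on a fixed element is continuous in $\nu$. We put $v_\nu=v_{0,\nu}$.

\begin{proposition}\label{skeleton}
The set $\Sk_\pi(Q)=\{v_{\pi,\nu}\}$ and the rank of $L$ do not depend on the torus $T$ of $Q$.
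\end{proposition}
\begin{proof}
Let $T'$ be another torus of $Q$, with data $L'$, $Y'^m$, $\omega'$. By symmetry and continuity, it suffices to consider $v=v_{\pi,\nu}$ with $\nu(m)\notin\ZZ$ for all $m\neq0$.

The completion $\widehat T$ for $v$ consists of series with coefficients in the completion $\widehat\kk$. Each nonzero series has a unique term of least value. So $\widehat T$ is a skew field containing $Q$, and every nonzero element is a monomial times an element of $U=\{u\mid v(u-1)>0\}$. The constant term $\ct:\widehat T\ra\widehat\kk$ is a continuous trace. By the Campbell--Hausdorff formula, $\ct\circ\log:U\ra\widehat\kk$ is a group morphism, and it is invariant under conjugation.

Write $Y'^m=c_mY^{r(m)}u_m$ with $u_m\in U$. The map $r:L'\ra L$ is additive and preserves degrees. The scalar $\omega'(m,n)/\omega(r(m),r(n))$ is a product of conjugates of $u_m,u_n,u_m^{-1},u_n^{-1}$. Hence it lies in $U$ and has logarithm $0$, so it equals $1$. As $T'$ is nondegenerate, $r$ is injective. The values $v(Y'^m)$ are therefore distinct modulo $\ZZ$, which forces $v$ to be monomial on $T'$.
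\end{proof}

\subsection{Monic elements}
In this subsection $\kk=\FF$, and $\pi$ runs over the valuations given by the prime elements of $\Lambda$. Fix a torus $T$ of $Q$ together with its basis. An element $f\in Q$ is \emph{integral} if $v_{\pi,0}(f)\geq0$ for all $\pi$. For injective $\nu$, each nonzero $f\in Q$ has a unique leading term $cY^m$, defined by $v_\nu(f-cY^m)>v_\nu(f)$.

\begin{definition}
A nonzero homogeneous $f\in Q$ is \emph{monic} if $v_{\pi,0}(f)=0$ for all $\pi$, and its leading coefficient lies in $\Lambda^\times$ for every injective $\nu$.
\end{definition}

Monic elements form a group. A homogeneous $f\in T$ is monic if and only if its coefficients lie in $\Lambda$ and those at the vertices of its Newton polytope are units. If the basis of another torus $T'$ of $Q$ is monic, then $T$ and $T'$ define the same monic and integral elements, by Proposition \ref{skeleton}. By continuity in $\nu$, we also have:
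\begin{equation}\label{normalize}
\parbox{0.85\textwidth}{if $g$ is monic, $f$ is a scalar multiple of a monic element, and $v(f-g)>v(g)$ for some $v\in\Sk_0(Q)$, then $f$ is monic.}
\end{equation}

The next result is the source of all rigidity in this article.

\begin{proposition}\label{rigid}
Let $\cS\subset T$ be a finite set of monic elements. Suppose that the exponents of the monomials in $\cS$ generate $L$, and that $v_\nu\geq0$ on $\cS$ only for $\nu=0$. Then every torus $T'$ of $Q$ containing $\cS$ has a monic basis, obtained by rescaling.
\end{proposition}
\begin{proof}
Each $v_{\pi,0}$ is monomial on $T'$, and almost all of them vanish on its basis. Since $\Lambda$ is factorial, we may rescale this basis so that all of them do.

Fix $\pi$. The tori $T$ and $T'$ give two vector space structures on $\Sk_\pi(Q)$, both with origin $v_{\pi,0}$. Denote the two scalar multiplications by $s\cdot v$ and $s*v$. For $f\in\cS$ we have
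$$(s\cdot v)(f)=s\,v(f)\quad(s\geq0),\qquad (s*v)(f)\geq s\,v(f)\quad(0\leq s\leq1).$$
The equality holds because $f\in T$ is monic. The inequality holds because $f\in T'$, so that $s\mapsto(s*v)(f)$ is concave and vanishes at $0$.

For an integer $r\geq1$, the map $\Psi(v)=r\cdot(\frac1r*v)$ permutes the integer-valued points of $\Sk_\pi(Q)$, and $\Psi(v)\geq v$ on $\cS$. For such a point $v$, the set of integer-valued $v'$ with $v'\geq v$ on $\cS$ is finite: it is the set of lattice points of a polyhedron whose recession cone is zero. This set is stable under $\Psi$, so $v$ is periodic. Hence $\Psi(v)=v$ on $\cS$, and then $\Psi(v)=v$.

Let $Y'$ be a basis element of $T'$ and $\varphi(\nu)=v_{\pi,\nu}(Y')$. We have shown that $\varphi(\nu/r)=\varphi(\nu)/r$ for $\nu\in\Hom(L,\ZZ)$. So $\varphi(r\nu)=r\varphi(\nu)$ for rational $\nu$, and by continuity for all $\nu$. If $\nu$ is injective and $c$ is the leading coefficient of $Y'$, then $\varphi(r\nu)=\pi(c)+r\,v_\nu(Y')$ for large $r$. Therefore $\pi(c)=0$.
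\end{proof}

\subsection{Charts and the extremal projector}\label{charts}
Let $A$ be a graded noetherian domain. A \emph{chart} of $A$ is a torus $T\supset A$ of $Q(A)$ such that, for each $f\in T$, there is a monomial $a\in A$ with $fa\in A$. Then $T$ is a localization of $A$, the exponents of the monomials in $A$ generate $L$, and $T$ is a chart of every graded noetherian ring between $A$ and $T$. Put
$$S(A)=\{f\in Q(A)\mid f\mathfrak a\subset A\text{ for some nonzero graded ideal }\mathfrak a\}.$$
It is contained in every graded-simple localization of $A$. If $f\neq 0$ is homogeneous and $fA=Af$, then $f^{\pm1}\in S(A)$, so $f$ is a monomial in every chart. In particular, if $A$ has a chart, the central elements of degree $0$ in $Q(A)$ are scalars.

Given a character $h$ and a homogeneous $d$, we write $\delta_d(f)=df-h(f)fd$.

\begin{lemma}\label{boson}
Suppose that $A$ has a chart, and put $Q=Q(A)$. Let $\delta:A\ra A$ be linear and homogeneous of degree $\chi$, with $\delta(ab)=\delta(a)b+h(a)a\delta(b)$ and $\la=h(\chi)\neq1$.

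\noindent (1). We have $\delta=\delta_d$ for a unique $d\in Q$ of degree $\chi$, and $d\in S(A)$.

\noindent (2). Let $\delta\neq0$ be locally nilpotent on $A$, let $Q^\delta$ be its kernel in $Q$, and let $\tau=d^{-1}$. Then $A\subset Q^\delta[\tau]=\bigoplus_{j\geq0}\tau^jQ^\delta$, and for homogeneous $f\in Q^\delta$,
\begin{equation}\label{fock}
f\tau=h(f)\tau f,\qquad\delta(\tau^jf)=(1-\la^{-j})\tau^{j-1}f.
\end{equation}
The constant coefficient $\rho:A\ra Q^\delta$ is an algebra morphism, $Q(\rho(A))=Q^\delta$, and all coefficients of elements of $A$ lie in $\rho(A)$.

\noindent (3). In the situation of (2), every nonzero homogeneous normal element of $A$ is of the form $\tau^mn_0$, with $n_0$ normal in $\rho(A)$.
\end{lemma}
\begin{proof}
(1). Extend $\delta$ to a chart $T$ and decompose it according to the $L$-grading. Each component has the form $Y^n\mapsto c(n)Y^mY^n$ with $\deg Y^m=\chi$. Applying it to $Y^nY^m=\omega(n,m)Y^mY^n$ gives
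$$(1-\la)c(n)=c(m)\big(1-h(Y^n)\omega(n,m)\big).$$
So the component is a multiple of $\delta_{Y^m}$, and $d$ exists. It is unique because $\delta_d(d)=(1-\la)d^2$. The nonzero graded right ideal $\{a\in A\mid da\in A\}$ is two-sided, since $dba=h(b)bda+\delta(b)a$.

(2). The formulas (\ref{fock}) follow from $\delta=\delta_d$. They show that the sum is direct and that $\delta$ is surjective on it, so it contains every element killed by a power of $\delta$. The coefficient of $\tau^j$ in $a$ is a multiple of $\rho(\delta^ja)$. For homogeneous $f\in Q^\delta[\tau]$, the graded right ideal $\{a\in A\mid\delta^i(f)a\in A\text{ for all }i\}$ is nonzero and $\delta$-stable. So it contains a nonzero homogeneous element of $Q^\delta$. Hence $Q^\delta[\tau]$ is a localization of $A$, and $Q(\rho(A))=Q^\delta$.

(3). By Lemma \ref{laurent}, $Q^\delta[\tau^{\pm1}]$ is a graded-simple localization of $A$. A homogeneous normal $n\neq0$ is a unit there, so $n=\tau^mn_0$. Now compare the coefficients of $\tau^m$ in $nA=An$.
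\end{proof}

By (\ref{fock}), $\delta$ and left multiplication by $\tau$ satisfy the q-Boson relation, up to a scalar. The decomposition in (2) is that of \cite{Kas91} and \cite{Fan10}, and $\rho$ is the extremal projector.

\section{Graded primes of quantum nilpotent algebras}\label{part2}

\subsection{Definitions and known results}\label{known}
\begin{definition}\label{qna}
A \emph{quantum nilpotent algebra} over $(\kk,\Gamma)$ is a graded iterated Ore extension
$$R=\kk[x_1][x_2;\sigma_2,\delta_2]\cdots[x_N;\sigma_N,\delta_N]$$
with homogeneous $x_i$ and locally nilpotent $\delta_i$ (where $\delta_1=0$), such that:

\noindent (1). $\sigma_i(b)=h_i(b)b$ for a character $h_i$ with $h_i(x_i)\neq1$;

\noindent (2). the degrees of the $x_i$ with $\delta_i=0$ are part of a basis of $X$.
\end{definition}

A CGL extension is \emph{torsion-free} if the eigenvalues of the $\sigma_i$ on the $x_j$, $j<i$, generate a torsion-free group. Every torsion-free CGL extension over $\CC$ satisfies Definition \ref{qna}, with $\Gamma$ any nontrivial finitely generated torsion-free subgroup of $\CC^\times$ containing these eigenvalues. Indeed, (2) holds for the grading by the maximal torus \cite[Section 5]{GY16}. If $\delta_i\neq0$, then $\deg x_i$ lies in the span of the earlier degrees; otherwise $h_i(x_i)$ may be chosen freely.

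We argue by induction on $N$ and always write $R=B[x;\sigma,\delta]$, $h=h_N$, $\la=h(x)$. The following facts are known.

\smallskip
\noindent\textbf{(F1)} \cite{GL00}. $R$ has finitely many graded primes, and they are completely prime.

\noindent\textbf{(F2)} \cite{Cau03}. There is an injective algebra morphism
$$\theta:B\ra R[x^{-1}],\qquad\theta(b)=\sum_{m\geq0}\partial_m(b)x^{-m},\qquad\partial_m=\frac{\delta^m\sigma^{-m}}{(1-\la)\cdots(1-\la^m)},$$
and $R[x^{-1}]=\theta(B)[x^{\pm1};h]$.

\noindent\textbf{(F3)} \cite{GLa20}. If $J\subsetneq K$ are primes, $K/J$ contains a nonzero normal element of $R/J$. For graded $J,K$ we may take it homogeneous, by passing to an extreme component.

\noindent\textbf{(F4)} \cite{LLR06}, \cite[Section 4]{GY16}. Every nonzero graded prime contains a \emph{prime element}: a nonzero homogeneous normal $y$ with $Ry$ completely prime. We have $yx_i\in\Gamma x_iy$. If $\delta=0$, the prime elements of $R$ are, up to scalars, $x$ and those of $B$. Otherwise they are those of $B$, except that one of them, $y'$, is replaced by some $y'x-c$ with $c\in B$.

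\smallskip
A diagonal automorphism of $R$ is determined by its values on the $x_i$ with $\delta_i=0$. So each prime element $y$ has a character $h_y$ with $yf=h_y(f)fy$.

For a graded prime $J$, put $Q_J=Q(R/J)$ and $S_J=S(R/J)$. By (F1) and (F3), some homogeneous normal $n_J\neq0$ of $R/J$ lies in all nonzero graded primes of $R/J$. Then $S_J=(R/J)[n_J^{-1}]$, and it is graded-simple. We say that $K$ \emph{covers} $J$ if it is minimal among the graded primes strictly containing $J$. The same notations are used for $B$, whose graded primes are denoted by $I$.

\subsection{Cauchon localizations}
By (F2) and Lemma \ref{laurent}, a graded prime $K$ of $R$ is either $I+Rx$ with $\delta(B)\subset I$, or $I^\theta=R\cap\theta(I)[x^{\pm1}]$ with $I$ arbitrary. Starting from $\kk$, define a localization $R_K$ of $R$ and a nondegenerate quantum torus $T_K\subset R_K$ by
\begin{align*}
R_K&=B_I[x;\sigma,\delta],& T_K&=T_I&&\text{if }K=I+Rx,\\
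R_K&=\theta(B_I)[x^{\pm1};h],& T_K&=\theta(T_I)[x^{\pm1};h]&&\text{if }K=I^\theta.
\end{align*}
This also gives $T_K$ a basis. Let $L_K$ be its lattice, and let $E_K$ be the set of monomials of $T_K$ lying in $R$. By induction, $R_K=R[E_K^{-1}]$, and there is an algebra retraction $\ve_K:R_K\ra T_K$ with $R\cap\ker\ve_K=K$. In the first case $\ve_K(x)=0$, and we use that a $\sigma$-stable Ore set of $B$ is an Ore set of $R$. Through $\ve_K$, the torus $T_K$ is a chart of $R/K$.

\subsection{Contraction to $B$}\label{contraction}
Call $I$ \emph{stable} if $\delta(I)\subset I$. The contraction of a graded prime of $R$ is stable. For stable $I$, Lemma \ref{boson} applied to $B/I$ gives an element $d=d_I\in S_I$. With $z=x-d$, we have $Q_I[x;\sigma,\delta]=Q_I[z;h]$. By Lemma \ref{laurent}, exactly two graded primes of $R$ contract to $I$: the ideal $IR=I^\theta$, and the kernel $I^+$ of the morphism $R\ra Q_I$ with $x\mapsto d$.

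If $d=0$, then $I^+=I+Rx$. If $d\neq0$, let $I'\supsetneq I$ be the kernel of $\rho:B\ra Q_I^\delta$, and identify $Q_{I'}$ with $Q_I^\delta$. On $Q_I^\delta[\tau]$, Cauchon's map is given by
\begin{equation}\label{theta}
\theta(\tau)=\tau-x^{-1}=\tau zx^{-1},\qquad\theta(f)=f\quad(f\in Q_I^\delta).
\end{equation}
So $\theta$ becomes $\rho$ modulo $I^+$, and
$$I^+=(I')^\theta,\qquad R/I^+=(B/I)[d],\qquad T_{I^+}=T_{I'}[\tau^{\pm1}].$$
By Lemma \ref{boson}(2) and (3), this torus contains $B/I$ and $n_I^{-1}$, hence $S_I$. Comparing our two lists of graded primes of $R$, we see that the primes $I'$ are exactly the unstable graded primes of $B$.

\subsection{A valuative criterion}
Let $C_J$ be the set of $v\in\Sk_0(Q_J)$ that are nonnegative on $R/J$. In any chart it is a pointed polyhedral cone, defined by the exponents occurring in the $x_i$. The \emph{centre} of $v\in C_J$ is the graded prime $\{f\in R\mid v(f)>0\}$. It equals $J$ only for $v=0$.

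\begin{proposition}\label{normal}
If $f\in S_J$ and $v(f)\geq0$ for all $v\in C_J$, then $f\in R/J$.
\end{proposition}
\begin{proof}
If $x\in J$, this is the induction hypothesis. Let $J=I_1^\theta$. Then $f$ lies in the graded-simple localization $\theta(S_{I_1})[x^{\pm1};h]$, say $f=\sum\theta(f_j)x^j$. Each $v\in C_{I_1}$ gives an element of $C_J$ whose value on such a sum is $\min v(f_j)$. By induction all $f_j$ lie in $B/I_1$. So $fx^r\in R/J$ for some $r\geq0$.

If $J=IR$, then $f\in Q_I[z^{\pm1};h]$, and the $z$-adic valuation belongs to $C_J$. So $f$ is a polynomial in $x$ over $Q_I$. Its coefficients are those of $fx^r$, and lie in $B/I$.

If $J=I^+$ with $d\neq0$, then $S_I$ is a graded-simple localization of $R/J=(B/I)[d]$, so $f\in S_I$. Suppose $r\geq1$. Write $fd^r=b+gd$ with $b\in B/I$ and $g\in R/J$. Then
\begin{equation}\label{descent}
b\tau=fd^{r-1}-g\in S_I.
\end{equation}
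Let $v\in C_I$. If $v(d)\geq0$, then $v\in C_J$ and the right side has nonnegative value. If $v(d)<0$, the left side has positive value. By induction $b\tau\in B/I$. Hence $fd^{r-1}\in R/J$, and we can lower $r$ to $0$.
\end{proof}

\subsection{Valuations with a given centre}
For graded primes $J\subset K$, we define a chart $T_{JK}$ of $R/J$ adapted to $K$. If $K=I_1^\theta$, then $J=I^\theta$ with $I\subset I_1$, and we take $T_{JK}=\theta(T_{II_1})[x^{\pm1};h]$. If $K=I_1+Rx$, put $I=J\cap B$; we take $T_{JK}=T_{II_1}$ when $J=I^+$, and $T_{JK}=T_{II_1}[z^{\pm1};h]$ when $J=IR$. Each of these tori is obtained from $R/J$ by successively inverting monomials, so it is a chart.

By construction, $R_K$ maps into $T_{JK}$, the monomials of $T_K$ go to monomials, and $L_K$ becomes a direct summand of the lattice of $T_{JK}$. Let $\Sigma_{JK}$ be the set of $v\in C_J$ with centre $K$. We identify valuations with linear forms by means of $T_{JK}$.

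\begin{proposition}\label{cones}
(1). $\Sigma_{JK}$ is a nonempty open convex cone in $L_K^\perp$. For $f\in R_K$, the terms of $f$ in $T_{JK}$ with exponents in $L_K$ add up to $\ve_K(f)$, and all other terms have positive value on $\Sigma_{JK}$.

\noindent (2). The closure of $\Sigma_{JK}$ is $C_J\cap L_K^\perp$, and the centres of its elements lie in $K$.

\noindent (3). If $f\in S_J$ and $v(f)\geq0$ for all $v\in\Sigma_{JK}$, then $fa\in R/J$ for some $a\in E_K$.

\noindent (4). A graded prime not contained in $K$ meets $E_K$.
\end{proposition}
\begin{proof}
(1). The algebra $R_K$ is generated by $T_K$ and the elements $u_i=x_i-\ve_K(x_i)$ of $\ker\ve_K$. A valuation with centre $K$ vanishes on $E_K$, so
$$\Sigma_{JK}=\{\nu\in L_K^\perp\mid v_\nu(u_i)>0\text{ for all }i\}.$$
This gives everything except nonemptiness.

Suppose first that $K$ covers $J$. Let $v_1,\dots,v_s$ generate the cone $C_J$. Assume that no $v_i$ with $v_i(n_J)>0$ has its centre inside $K$, and choose a homogeneous $a\notin K$ in all these centres. By Proposition \ref{normal}, $n_J^{-1}a^r\in R/J$ for large $r$. So $a^r\in K$, which is absurd. Thus some nonzero $v_i$ has its centre inside $K$, hence equal to $K$.

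Next let $J\subset K\subset K_1$, $\nu\in\Sigma_{JK}$ and $\nu_1\in\Sigma_{KK_1}$. View $\nu_1$ as a linear form on $L_K$, and extend it to the lattice of $T_{JK}$. For large $s$, the valuation given by $\nu_1+s\nu$ is positive on the $u_i$ and agrees with $\nu_1$ on $T_K$. So it has centre $K_1$. The general case follows along a chain of covers.

(2). Both sets are defined in $L_K^\perp$ by the inequalities $v_\nu(u_i)\geq0$. If $f\in R\setminus K$, then $f$ has an exponent in $L_K$, so $v_\nu(f)\leq0$ for $\nu\in L_K^\perp$.

(3). If $v_i\in L_K^\perp$, then $v_i(f)\geq0$ by (2). Each other $v_i$ is positive on some element of $E_K$. So there is $a\in E_K$ with $v_i(fa)\geq0$ for all $i$, and Proposition \ref{normal} applies.

(4). If $J$ does not meet $E_K$, an element of $\Sigma_{0J}$ vanishes on $L_K$. By (2), its centre $J$ lies in $K$.
\end{proof}

The dimension of $\Sigma_{JK}$ is $\operatorname{rk}L_J-\operatorname{rk}L_K$. If $K$ covers $J$, the boundary of $\Sigma_{JK}$ in $L_K^\perp$ is $\{0\}$. So $K$ covers $J$ if and only if $\Sigma_{JK}$ is a ray.

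\begin{lemma}\label{stable}
Let $I\subsetneq I_2$ be stable graded primes of $B$. Then $I$ has a stable cover $I_1\subset I_2$. For every stable cover $I_1$ of $I$, the element $d_I$ has nonnegative value on $\Sigma_{II_1}$, and its terms in $T_{II_1}$ with exponents in $L_{I_1}$ add up to $d_{I_1}$.
\end{lemma}
\begin{proof}
By Section \ref{contraction}, the only cover of $I$ that can be unstable is $I'$. So suppose that $I'\subsetneq I_2$ covers $I$, and choose a cover $I_3\subset I_2$ of $I'$. The closure of $\Sigma_{II_3}$ is a pointed cone of dimension two. The centres of its two edges are covers of $I$ inside $I_3$. They cannot both be $I'$, since $\Sigma_{II'}$ is a single ray.

Let $v\in\Sigma_{II_1}$ have value group $\ZZ$, and let $O$ be the image of $B_{I_1}$ in $Q_I$. The values of the monomials in $S_I$ form a monoid which generates $\ZZ$ and contains $\pm v(n_I)\neq0$. So some monomial $\varpi\in S_I$ has value $1$. By Proposition \ref{cones}(1) and (3), $O=T_{I_1}[\varpi]$ and $I_1O=\varpi O$. Both are $\delta$-stable, so $v(\delta f)\geq v(f)$ on $O$, and then on $Q_I$. From $\delta(d_I)=(1-\la)d_I^2$ we get $v(d_I)\geq0$. Thus $d_I\in O$, and its class modulo $\varpi$ is $d_{I_1}$ by uniqueness.
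\end{proof}

\subsection{Construction of locally nilpotent skew derivations}\label{roots}
The result of this subsection will let us deform the parameters of a given algebra.

For a prime element $y$ of $R$, let $v_y$ be the $y$-adic valuation. It spans $\Sigma_{0,Ry}$, and its graded residue ring is $Q(R/Ry)$. By (F4), $S(R)$ is obtained by inverting the prime elements, and $R=\{f\in S(R)\mid v_y(f)\geq0\text{ for all }y\}$. It follows that a nonzero homogeneous element of $Q(R)$ normalizing $R$ is a Laurent monomial in the prime elements, up to a scalar. Put $R^y=\{f\in S(R)\mid v_y(f)\geq0\}$.

\begin{definition}
A \emph{germ} at $y$ is a homogeneous $e\in Q(R)$ together with a character $h$, such that $v_y(e)=-1$, $h(e)\neq1$, and conjugation by $e$ induces $f\mapsto h(f)f$ on $Q(R/Ry)$. A \emph{root} at $y$ is a germ $d\in S(R)$ such that $\delta_d$ is locally nilpotent on $R^y$.
\end{definition}

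For a germ $d\in S(R)$, the map $\delta_d$ automatically preserves $R^y$. Write $e\sim e'$ if $v_y(e-ce')\geq0$ for some $c\in\kk^\times$. By the remarks in Section \ref{charts}, applied to $R/Ry$:
\begin{equation}\label{germs}
\parbox{0.85\textwidth}{the part of a germ of value $-1$ is a single monomial of $T_{0,Ry}$, and two germs at $y$ with the same degree and character are equivalent.}
\end{equation}
If $\delta\neq0$, the prime $y'x-c$ in (F4) generates $0^+$. So the element $d=y'^{-1}c$ attached to $I=0$ is a root of $B$ at $y'$, with $y'd\in B$. (It is not in $B$, since no $\delta^n(d)$ vanishes.)

Let $d$ be a root at $y$, and apply Lemma \ref{boson} to $R^y$. If $f\in Q^\delta$ is homogeneous and $v_y(f)=i$, then $d$ conjugates $fd^i$ by the scalar $h(f)$, and its residue by $h(f)h(d)^i$. So $i=0$. Hence $v_y$ is the $\tau$-adic valuation, $Q^\delta\cong Q(R/Ry)$, $y\in\tau Q^\delta$, and the other prime elements lie in $Q^\delta$. For $r\geq0$ and a Laurent monomial $n$ in the other prime elements, we deduce:
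\begin{equation}\label{power}
\text{if $n(dy)^rd$ is a germ for some character, then it is a root.}
\end{equation}
Indeed, its skew derivation kills $Q^\delta$ and sends $\tau$ into $Q^\delta$.

\begin{proposition}\label{lift}
For every germ $e$ at $y$ there is a root $d$, with the same degree and character, such that $v_y(d-e)\geq0$. If $ey\in R$, then $d-e\in R$, and $\delta_d$ is a locally nilpotent skew derivation of $R$.
\end{proposition}
\begin{proof}
In this proof, $h$ is the character of $e$ and $\la=h(e)$. The data of the last step $R=B[x;\sigma',\delta']$ carry primes: $h',\la',d',\tau',y'$. Put $z=x-d'$, and $y'=1$ if $\delta'=0$. It suffices to find a root $d\sim e$.

\emph{Case 1: $y$ is a prime element of $B$.} By (\ref{germs}), $e\sim\theta(e_0)x^j$ with $e_0\in Q(B)$. Conjugating $\theta(B)$ and $x$ shows that $h(x)h'(e_0)=1$, and that $e_0$ is a germ of $B$ with character $h_0=hh'^{-j}$ and $h_0(e_0)=\la$. Let $d_0\sim e_0$ be a root of $B$. For the character $h$, the skew derivation of $\theta(d_0)x^j$ kills $x$ and is locally nilpotent on $\theta(B^y)[x^{\pm1}]$. That of $d_0z^j$ kills $z$ and is locally nilpotent on $B^y[z^{\pm1}]$. Both rings contain $R^y$, and $v_y\geq0$ on them. So both elements are germs equivalent to $e$, and it remains to see that one of them lies in $S(R)$. This is clear if $\delta'=0$.

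Let $\delta'\neq0$, and let $v\in\Sk_0(Q(B))$ be given by an injective linear form. Expand $d'$ in powers of $d_0^{-1}$ and $d_0$ in powers of $\tau'$, as in Lemma \ref{boson}. Let $i$ and $i'$ be the respective exponents of the terms of least value. Note that $i\geq v_y(d')\geq0$. By (\ref{fock}), modulo terms of higher value,
$$d_0d'\equiv h_0(x)\la^i\,d'd_0,\qquad d'd_0\equiv h'(d_0)\la'^{\,i'}d_0d'.$$
Hence $\la^i=\la'^{\,j-i'}$. As $\Gamma$ is torsion-free, $j-i'$ cannot take both signs when $v$ varies. So the exponents of $\tau'$ in $d_0$ are either all at most $j$ or all at least $j$.

In the first situation $\theta(d_0)x^j\in S(R)$. Indeed $y'z$ is proportional to $\theta(y')x$, so after multiplying by prime elements of $R$ we may assume $d_0\in B$; then $\partial_m(d_0)=0$ for $m>j$. In the second situation $d_0y'^{-j}\in B^{y'}$, and $d_0z^j$ is proportional to $d_0y'^{-j}(y'z)^j\in S(R)$.

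\emph{Case 2: $y=y'z$.} Now $v_y$ is the $z$-adic valuation, so $e\sim n_1z^{-1}$, where $n_1\in Q(B)$ normalizes $B$. We may write $n_1=ny'^m$, with $n$ a Laurent monomial in the other prime elements. If $\delta'=0$ or $m\geq-1$, then $n_1z^{-1}\in S(R)$. Its skew derivation lowers the degree in $Q(B)[z]$, so it is a root.

For $m\leq-2$, it suffices by (\ref{power}) to construct a root $d\sim y'^{-2}z^{-1}$, with character $h=h_{y'}^{-2}h'^{-1}$. Since $y'\in\tau'Q(B)^{\delta'}$, formula (\ref{fock}) gives $h_{y'}(x)h'(y')=\la'^{-1}$. Consequently $h(y'^{-2}\tau')=\la'^{-1}$, and $y'^{-2}\tau'$ is a germ of $B$ at $y'$ with character $h$. Let $d_0$ be a root of $B$ with $v_{y'}(d_0-y'^{-2}\tau')\geq0$. Let $D\subset Q(B)$ be the kernel of its skew derivation, and put
$$d=d_0+\la'^{-1}y'^{-2}z^{-1},\qquad\tilde d=(y'^2d_0)^{-1},\qquad\tilde x=z+\tilde d.$$
We have $v_{y'}(d'-\tilde d)\geq0$, so $x-\tilde x=d'-\tilde d\in D[d_0^{-1}]$. Thus $R^y$ lies in the algebra generated by $D$, $d_0^{-1}$ and $\tilde x$.

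The skew derivation of $d_0$ kills $D$ and $z$, and sends $\tilde d$ to $(1-\la'^{-1})y'^{-2}$. That of $y'^{-2}z^{-1}$ kills $Q(B)$ and sends $z$ to $(1-\la')y'^{-2}$. So $\delta_d$ kills $D$ and $\tilde x$, and sends $d_0^{-1}$ to a scalar. Hence it is locally nilpotent on $R^y$. Finally,
$$dzy'=h'(y')d_0y'x+\big(\la'^{-1}y'^{-1}-h'(y')d_0y'd'\big).$$
Both coefficients lie in $B^{y'}$, because $h'(y')d_0y'\tilde d=\la'^{-1}y'^{-1}$. So $d\in S(R)$, and $d$ is a root.

For the last assertion, let $ey\in R$. Suppose that $v_{y_1}(d-e)=-r<0$ for another prime element $y_1$. Then $dy_1^r$ is a germ with character $hh_{y_1}^r$ and the same $\la$, so it is a root by (\ref{power}). It is congruent modulo $y_1$ to $b=(d-e)y_1^r\in R^y$, and $v_{y_1}(b)=0$. The $s$-th power of its skew derivation sends $b$ to $(1-\la)\cdots(1-\la^s)b^{s+1}$ modulo $y_1$. This is never zero, a contradiction. So $d-e\in R$, and $\delta_d$ preserves $R$.
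\end{proof}

\section{Construction of semiclassical limits}\label{part3}

In this section $R$ is a quantum nilpotent algebra over $(\FF,\Gamma)$. Monic and integral elements of $Q_J$ are defined by the basis of $T_J$. Let $\cR$ and $\cB$ be the $\Lambda$-spans of the ordered monomials in the generators of $R$ and $B$.

\subsection{Integral forms}
\begin{proposition}\label{integral}
The generators can be rescaled by elements of $\FF^\times$ so that, at every step of the tower:

\noindent (1). $\partial_m(\cB)\subset\cB$. Hence $\cR$ is a $\Lambda$-algebra and $\cR[x^{-1}]=\theta(\cB)[x^{\pm1};h]$.

\noindent (2). If $\delta(B)\not\subset I$, then $\partial_m(b)$ is monic in $Q_I$ for some $m\geq1$ and some homogeneous $b\in\cB$.

\noindent (3). Each $x_i$ is zero or monic in each $Q_J$.

\noindent (4). For $J\subset K$, the basis of $T_K$ is monic in $Q_J$.

\noindent (5). The image of $\cR$ in $R/J$ is the set of integral elements of $R/J$.
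\end{proposition}

Note first that (3) implies:
\begin{equation}\label{allcharts}
\text{every torus of $Q_J$ containing $S_J$ has a monic basis.}
\end{equation}
To see this, apply Proposition \ref{rigid} to $T_J$. Let $\cS$ consist of the nonzero $x_i$, the basis monomial proportional to $n_J^{-1}$, and enough basis monomials from $R/J$. A valuation that is nonnegative on $\cS$ is nonnegative on the graded-simple ring $S_J$. So it has centre $J$ and is zero.

\begin{proof}
Assume the proposition for $B$. Let $I$ be stable with $d_I\neq0$. By (\ref{allcharts}), the monomials of $T_{I'}[\tau^{\pm1}]$ are scalar multiples of monic elements of $Q_I$. We first remove these scalars.

A basis monomial $a\in E_{I'}$ is monic in $Q_I$ by (4), and $a-\rho(a)$ has positive $\tau$-adic value. By (\ref{normalize}), $\rho(a)$ is monic. So the basis of $T_{I'}\subset Q_I^\delta$ is monic in $Q_I$.

Rescale $x$ so that $d_I$ is monic for $I=0$. Suppose that $d_I$ is monic, and let $I_1$ be a stable cover of $I$ with $d_{I_1}\neq0$. By (4) and (\ref{allcharts}), $T_{II_1}$ has a monic basis extending that of $T_{I_1}$. By Lemma \ref{stable}, $d_{I_1}$ is the sum of the terms of $d_I$ on a face of its Newton polytope, so it is monic. The same lemma joins $0$ to any stable prime by stable covers. Therefore \emph{all nonzero $d_I$ are monic}, and the basis of $T'=T_{I'}[\tau^{\pm1}]$ is monic in $Q_I$.

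(1). Let $\delta\neq0$ and $I=0$. By (\ref{fock}), $\partial_m(\tau^jf)$ is $\tau^{j-m}f$ times a unit of $\Lambda$ and a Gaussian binomial coefficient in $\la$. So $\partial_m$ preserves the integral elements of $B$, which form $\cB$ by (5). In particular $\delta(\cB)\subset(1-\la)\cB$. The inclusion $\cB\subset\theta(\cB)[x^{-1}]$ follows by induction on the order of nilpotence.

(2). The prime in question is $I$ or $I'$, for a stable $I$ with $d_I\neq0$. After rescaling, $n_I=\tau^mn_0$ with $n_0$ a basis monomial of $T_{I'}$, and $m\geq1$ because $n_I\in I'/I$. By (5), $n_I$ lifts to $\cB$. Now $\partial_m(n_I)\in\Lambda^\times n_0$ is monic both in $Q_I$ and in $Q_{I'}$.

(3). Let $I=J\cap B$. We show that monic elements of $Q_I$ are monic in $Q_J$, and that $x$ is zero or monic. This is clear if $d_I=0$. If $d_I\neq0$ and $J=I^+$, it holds because $T_J=T'$. Let $d_I\neq0$ and $J=IR$. The tori $T_J=\theta(T_I)[x^{\pm1}]$ and $\theta(T')[x^{\pm1}]$ define the same monic elements, and so do $T_I[z^{\pm1}]$ and $T'[z^{\pm1}]$. For the last torus, $x=z+\tau^{-1}$ and $\theta(\tau)=\tau zx^{-1}$ are monic. By (\ref{theta}), all four tori define the same monic elements.

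(4). If $x\notin K$, apply $\theta$ to (4) for $B$. If $x\in K$, the basis of $T_K$ is monic in $Q_{J\cap B}$, hence in $Q_J$ by the proof of (3).

(5). One inclusion follows from (3). For the other, let $f\in R/J$ be integral; we may assume $x\notin J$. Applying (5) for $B$ to the coefficients of $f=\sum\theta(f_j)x^j$, we find $fx^r$ in the image of $\cR$ for some $r$. If $J=IR$, compare coefficients of powers of $x$. If $J=I^+$ and $r\geq1$, take $b$ and $g$ in (\ref{descent}) in the images of $\cB$ and $\cR$. We saw that $b\tau\in B/I$. It is integral, so it comes from $\cB$, and we can lower $r$.
\end{proof}

From now on the generators are normalized in this way, and all charts carry monic bases.

\subsection{Central elements}
Let $Z_J\subset X$ be the group of degrees of the homogeneous central units of $Q_J$. These elements are monomials in every chart. Choose monic ones $\zeta^J_\chi$, $\chi\in Z_J$, multiplicatively in $\chi$. For $J\subset K$, define the monoid
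$$M_{JK}=\{\chi\in Z_J\mid v(\zeta^J_\chi)\geq0\text{ for all }v\in\Sigma_{JK}\}.$$
By Proposition \ref{cones}(1), $\chi$ lies in the group of units $M_{JK}^\times$ if and only if the exponent of $\zeta^J_\chi$ in $T_{JK}$ lies in $L_K$. In that case $\chi\in Z_K$, and by Proposition \ref{integral}(4),
\begin{equation}\label{restriction}
\zeta^J_\chi=c_{JK}(\chi)\,\gamma_{JK}(\chi)\,\zeta^K_\chi\quad\text{in }T_K,\qquad c_{JK}(\chi)\in\CC^\times,\quad\gamma_{JK}(\chi)\in\Gamma.
\end{equation}
The factor $\gamma_{JK}$ still depends on the parameters, but its square is a coboundary.

\begin{lemma}\label{bar}
There are morphisms $\kappa_J:Z_J\ra\Gamma$ with $\gamma_{JK}^2=\kappa_K/\kappa_J$ on $M_{JK}^\times$ for all $J\subset K$.
\end{lemma}
\begin{proof}
We construct a $\CC$-linear graded antiautomorphism $\beta$ of $R$ which inverts the elements of $\Gamma$ and preserves every graded prime. Suppose it is given on $B$. If $\delta=0$, put $\beta(x)=x$. Otherwise let $d$ be the root of $B$ at $y'$ that defines $\delta$. Then $\beta(d)$ is a germ at $y'$ with the same degree and character, and $y'\beta(d)\in B$. By (\ref{germs}), $\beta(d)=ud+b$ with $u\in\FF^\times$ and $b\in B$. Extend $\beta$ to $Q(B)[z;h]$ by $\beta(z)=uz$. Then $\beta(x)=ux+b$, so $\beta(R)=R$. It preserves each $IR$, hence also each $I^+$.

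Write $\beta(\zeta^J_\chi)=w_J(\chi)\zeta^J_\chi$ with $w_J(\chi)\in\FF^\times$. For $\chi\in M_{JK}^\times$, the element $\zeta^J_\chi$ is a fraction with denominator outside $K$, and (\ref{restriction}) gives its reduction modulo $K$. This reduction commutes with $\beta$, so $w_J\gamma_{JK}=\gamma_{JK}^{-1}w_K$. Let $\kappa_J$ be the composition of $w_J$ with a fixed retraction of groups $\FF^\times\ra\Gamma$.
\end{proof}

\subsection{Specializations}\label{points}
A \emph{quantum point} is an injective morphism $q:\Gamma\ra\CC^\times$. The fibre $R_q=\cR\otimes_\Lambda\CC$ at $q$ is a quantum nilpotent algebra over $\CC$.

A \emph{classical point} is an injective morphism $\ell:\Gamma\ra(\CC,+)$. Let $\mathfrak m\subset\Lambda$ be the augmentation ideal. By Proposition \ref{integral}(1), $\cR/\mathfrak m\cR$ is the polynomial ring $\CC[x_1,\dots,x_N]$. The commutator takes values in $\mathfrak m\cR$, and the linear form $\gamma-1\mapsto\ell(\gamma)$ on $\mathfrak m/\mathfrak m^2$ turns it into a Poisson bracket. This Poisson algebra $R_\ell$ is the \emph{semiclassical limit} of $\cR$ in the direction $\ell$. In it,
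$$\{x,b\}=\ell(h(b))\,bx-\ell(\la)\,\partial_1(b).$$

We let $\xi$ denote a point of either kind. \emph{At a classical point, the words ideal, prime and centre have their Poisson meaning.} For a chart $T$ of $R/J$, let $\cT$ be the $\Lambda$-span of its basis and $T_\xi$ the specialization of $\cT$. By Proposition \ref{integral}(5), $\cT$ is a localization of the image of $\cR$.

Since $\xi$ is injective on $\Gamma$, the centre of $T_\xi$ is spanned by the $\zeta^J_\chi$. Since $\Gamma$ is torsion-free, $L^0$ is a direct summand of $L$. So $T_\xi$ is the tensor product of its centre and a central simple quantum or Poisson torus. Its primes are therefore the ideals $\p T_\xi$, with $\p$ a prime of the centre, and they are completely prime.

We identify the centre with the group algebra $\CC[Z_J]$ by
$$[\chi]\mapsto\zeta^J_\chi\quad\text{if }\xi=\ell,\qquad[\chi]\mapsto q^{1/2}(\kappa_J(\chi))\,\zeta^J_\chi\quad\text{if }\xi=q,$$
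where $q^{1/2}:\Gamma\ra\CC^\times$ is a fixed morphism with square $q$. By Lemma \ref{bar}, relation (\ref{restriction}) becomes $[\chi]\mapsto c_{JK}(\chi)[\chi]$ at every point. Accordingly, we define an algebra morphism that does not depend on $\xi$:
$$r_{JK}:\CC[M_{JK}]\ra\CC[Z_K],\qquad[\chi]\mapsto\begin{cases}c_{JK}(\chi)[\chi]&\text{if }\chi\in M_{JK}^\times,\\0&\text{otherwise.}\end{cases}$$

\begin{remark}\label{usual}
Suppose that $R$ is given with generators spanning a form over the local ring $\Lambda_{\mathfrak m}$. Suppose that each nonzero operator $\delta_i/(1-h_i(x_i))$ preserves this form and is nonzero modulo $\mathfrak m$. The normalized $\partial_1$ has the same properties, by Proposition \ref{integral}(1) and (2). So the rescaling factors are units of $\Lambda_{\mathfrak m}$, and $R_\ell$ is the semiclassical limit of the given form. For quantum matrices, for example, we obtain the standard Poisson structure.
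\end{remark}

\section{Prime ideals of quantum nilpotent algebras}\label{part4}

\subsection{Classification and inclusions}
Keep the notations of Section \ref{part3}. For $\p\in\Spec\CC[Z_J]$, let $P_\xi(J,\p)$ be the preimage of $\p T_{J,\xi}$ in $R_\xi$.

\begin{theorem}\label{criterion}
At every point $\xi$, the map $(J,\p)\mapsto P_\xi(J,\p)$ is a bijection onto the set of primes of $R_\xi$. The graded primes are the $J_\xi=P_\xi(J,0)$. Moreover,
$$P_\xi(J,\p)\subset P_\xi(K,\p')\iff J\subset K\ \text{ and }\ r_{JK}\big(\p\cap\CC[M_{JK}]\big)\subset\p'.$$
\end{theorem}
\begin{proof}
\emph{Step 1: any chart of $R/J$ may replace $T_J$.} Let $T,T'$ be charts, and let $\mathfrak P$ be the preimage of $\p$ in the $\Lambda$-span of the $\zeta^J_\chi$. Suppose that $f\in\cR$ maps into $\mathfrak P\cT$. Clearing denominators, we find a basis monomial $a$ of $T$, in the image of $\cR$, with $fa\in\mathfrak P\cT'$. In $T'$, the element $a$ is monic. It is homogeneous, so its exponents are distinct modulo the radical. Hence $a$ is nonzero in the domain $T'_\xi/\p T'_\xi$, and $f$ maps into $\mathfrak P\cT'$.

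\emph{Step 2: every graded prime $P$ of $R_\xi$ is some $J_\xi$.} We use induction on $N$. If $x\notin P$, then $P$ extends to $R_\xi[x^{-1}]=\theta(B_\xi)[x^{\pm1};h]$. The proof of Lemma \ref{laurent} also works at a classical point, with $x^{-1}\{x,\cdot\}$ in place of conjugation. So the extension is generated by some $\theta(I_\xi)$, and $P=(I^\theta)_\xi$.

If $x\in P$, then $P=I_\xi+R_\xi x$ with $\partial_1(B_\xi)\subset I_\xi$. On a homogeneous element of $B_\xi$, the operator $\partial_m$ is a nonzero multiple of $\partial_1^m$, because the $\la$-factorials do not vanish at $\xi$. So $\partial_m(B_\xi)\subset I_\xi$ for all $m\geq1$. By Proposition \ref{integral}(2), $\delta(B)\subset I$, and $P=(I+Rx)_\xi$.

\emph{Step 3: every prime $P$ is some $P_\xi(J,\p)$.} The largest graded ideal in $P$ is prime, so it is some $J_\xi$. Then $P/J_\xi$ contains no nonzero homogeneous element. Hence it is the contraction of a prime of the localization $T_{J,\xi}$. Conversely, each $P_\xi(J,\p)$ is completely prime.

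\emph{Step 4: inclusions.} If $J\not\subset K$, then $J$ contains a basis monomial from $E_K$, by Proposition \ref{cones}(4). It lies in $\cR$ by Proposition \ref{integral}(4) and (5). Its class belongs to $P_\xi(J,\p)$ and is a unit in $T_{K,\xi}$, so there is no inclusion.

Let $J\subset K$, and work in the chart $T_{JK}$. By Proposition \ref{cones}(1), the exponents of any $f\in R_\xi$ are nonnegative on $\Sigma_{JK}$, and the image of $f$ in $T_{K,\xi}$ is the sum of its terms with exponents in $L_K$.

Assume the inclusion, and let $F\in\p\cap\CC[M_{JK}]$. By Proposition \ref{cones}(3), there is a basis monomial $a\in E_K$ with $\zeta^J_\chi a\in R/J$ for every $\chi$ occurring in $F$. These elements are monic, so they come from $\cR$. Thus $Fa$ is the image of an element of $P_\xi(J,\p)$. Its image in $T_{K,\xi}$ is $r_{JK}(F)a$, so $r_{JK}(F)\in\p'$.

Conversely, assume the condition on $r_{JK}$, and let $f\in P_\xi(J,\p)$. Write $f=\sum_iY^{m_i}F_i$, with the $m_i$ in distinct cosets of the radical and $F_i\in\CC[Z_J]$. Then $F_i\in\p$. Only the cosets meeting $L_K$ contribute to the image of $f$ in $T_{K,\xi}$, and for these we take $m_i\in L_K$. Then the exponents of $F_i$ are nonnegative on $\Sigma_{JK}$, that is, $F_i\in\CC[M_{JK}]$. The image of $f$ is the sum of the corresponding $Y^{m_i}r_{JK}(F_i)$, which lies in $\p'T_{K,\xi}$.

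For $J=K$ the criterion reads $\p\subset\p'$. So the parametrization is injective.
\end{proof}

\subsection{The orbit method}
Recall that a Poisson primitive ideal is the largest Poisson ideal inside a maximal ideal. A \emph{symplectic core} is the set of all points giving the same Poisson primitive ideal. We can now state the main theorem.

\begin{theorem}\label{main}
Let $A$ be a torsion-free CGL extension of length $N$ over $\CC$, with $\Gamma\subset\CC^\times$ and $X$ as in Section \ref{known}.

\noindent (1). There is an iterated Ore extension $\cR$ over $\CC[\Gamma]$ whose fibre at the inclusion $q:\Gamma\ra\CC^\times$ is isomorphic to $A$ as a graded algebra, and whose fibre at the trivial character is $\CC[x_1,\dots,x_N]$.

\noindent (2). For every injective $\ell:\Gamma\ra(\CC,+)$, there is a homeomorphism
$$\Spec A\cong\PSpec R_\ell$$
with the Poisson prime spectrum of the semiclassical limit. It is equivariant under the torus $\Hom(X,\CC^\times)$, and it matches primitive ideals with Poisson primitive ideals.

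\noindent (3). The resulting map $\CC^N\ra\Prim A$ is a topological quotient map for the Zariski topologies, and its fibres are the symplectic cores.
\end{theorem}

\subsection{Proof of Theorem \ref{main}}
(1). We show by induction on $N$ that $A\cong R_q$ for a quantum nilpotent algebra $R$ over $(\FF,\Gamma)$. We may suppose that $A=B_q[x;\sigma,\delta]$, where $B$ is defined over $\FF$ and $\sigma$ is given by a character $h$. If $\delta=0$, take $R=B[x;h]$.

Otherwise $\delta$ is defined by a root $d_A$ of $B_q$ at some prime element. By Theorem \ref{criterion}, $I\mapsto I_q$ is an isomorphism between the posets of graded primes. So this prime element generates $I_q$, where $I=By$ for a prime element $y$ of $B$. Normalize $y$ to be a basis monomial of $T=T_{0I}$.

The specialization $T_q$ is a chart of $B_q$. The linear form that defines $v_y$ on $T$ defines a valuation on $T_q$ with centre $I_q$ and value group $\ZZ$. This is the valuation at which $d_A$ has its pole. By (\ref{germs}), the part of $d_A$ of value $-1$ is a monomial. Let $e$ be the basis monomial of $T$ with the same exponent. As $q$ is injective, $e$ is a germ of $B$ at $y$ with character $h$.

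The monomial $ey\in T_I$ normalizes $B/I$, so it lies in $S_I$. The element $d_Ay$ has no poles, so it lies in $B_q$, and its class modulo $I_q$ is a nonzero multiple of $ey$. Thus the exponent of $ey$ occurs in an element of $B/I$, and $v(ey)\geq0$ for all $v\in C_I$. By Proposition \ref{normal}, $ey$ is the class of a homogeneous $c\in B$.

Apply Proposition \ref{lift} to the germ $cy^{-1}$. It gives a root $d\sim e$ such that $R=B[x;h,\delta_d]$ is a quantum nilpotent algebra. Rescale $x$ as in Proposition \ref{integral}. Then $d$ is monic, so its part of value $-1$ lies in $\Lambda^\times e$. Its specialization $d_q$ is therefore a root of $B_q$ with the same pole, degree and character as $d_A$. By (\ref{germs}), $d_A=ud_q+b$ with $u\in\CC^\times$ and $b\in B_q$. So $x\mapsto ux+b$ defines an isomorphism $A\ra R_q$.

(2). The criterion in Theorem \ref{criterion} does not involve $\xi$. Hence
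$$P_q(J,\p)\longmapsto P_\ell(J,\p)$$
is an isomorphism of posets. In both spectra, the closed sets are the finite unions of sets $\{P'\mid P'\supset P\}$ with $P$ in the spectrum. Indeed the rings are noetherian, and in characteristic zero the minimal primes over a Poisson ideal are Poisson. So the map is a homeomorphism.

On both sides the torus acts on $\p$ through the inclusion $Z_J\subset X$, which gives equivariance. By the Dixmier--Moeglin equivalences of \cite{GL00} and \cite[Section 4]{Goo06}, the primitive and the Poisson primitive ideals are the primes maximal in their strata. These are the $P_\xi(J,\p)$ with $\p$ maximal.

(3). The algebra $R_\ell$ has finitely many graded Poisson primes. By \cite[Section 4]{Goo06}, its Poisson primitive spectrum is then a topological quotient of its maximal spectrum $\CC^N$. Now apply (2). \qed

\subsection{q-Boson algebras}
Let $\g$ be a finite dimensional complex semisimple Lie algebra, and let $q\in\CC^\times$ not be a root of unity. Normalize the invariant form so that roots and weights pair to integers. The algebra $W_q(\g)$ is generated by the $f_i$ and $e_i'$, subject to the quantum Serre relations and
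$$e_i'f_j=q^{-(\alpha_i,\alpha_j)}f_je_i'+\delta_{ij}.$$

It is a quantum nilpotent algebra (compare \cite[Theorem 3.3]{Bi26}). Adjoin first the root vectors $f_\beta$, and then the root vectors $e'_\beta$, in a convex order whose initial segments generate left coideal subalgebras \cite{HS13}. The product formula of the Heisenberg double \cite{Fan10} and the Levendorskii--Soibelman relations give an iterated Ore extension, in which the automorphism attached to $e'_\beta$ is conjugation by the torus element $t_\beta$. The corresponding skew derivation lowers the degree of the $f_\gamma$ and is locally nilpotent on the earlier $e'_\gamma$, so it is locally nilpotent.

To obtain $B_q(\g)$, adjoin generators of the torus with zero skew derivations, and invert them. Whether $P_\xi(J,\p)$ contains one of these generators depends only on $J$. So Theorem \ref{main} gives:

\begin{corollary}
The prime and primitive spectra of $W_q(\g)$ and $B_q(\g)$ are homeomorphic to the Poisson prime spectra and the spaces of symplectic cores of their semiclassical limits.
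\end{corollary}

\noindent\textbf{Example.} Let $\g=\mathfrak{sl}_2$, let $\Gamma=t^{\ZZ}$, and put $B=\FF[f]$. The normalized generator is $x=(1-t^{-2})e'$. Then $\la=t^2$, $d=f^{-1}$ and $\tau=f$, and $\rho$ is Kashiwara's projector of the Fock module $\FF[f]$ onto its vacuum. For $\ell(t)=1$, the limit bracket is $\{x,f\}=2(1-fx)$. The symplectic cores are the points of the hyperbola $fx=1$ and the complement of this hyperbola. They correspond to the one-dimensional representations and to the zero ideal, which is the annihilator of the Fock module.

\begin{thebibliography}{99}

\bibitem{Bi26}
Y. Bi, \emph{Quantum cluster structures on bosonic extensions}. arXiv:2610.40058.

\bibitem{BG15}
K. A. Brown, K. R. Goodearl, \emph{Zariski topologies on stratified spectra of quantum algebras}. In: Commutative Algebra and Noncommutative Algebraic Geometry II, Math. Sci. Res. Inst. Publ. \textbf{68}, Cambridge Univ. Press, 2015, 63--91.

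\bibitem{Cau03}
G. Cauchon, \emph{Effacement des d\'erivations et spectres premiers des alg\`ebres quantiques}. J. Algebra \textbf{260} (2003), 476--518.

\bibitem{Con75}
N. Conze, \emph{Espace des id\'eaux primitifs de l'alg\`ebre enveloppante d'une alg\`ebre de Lie nilpotente}. J. Algebra \textbf{34} (1975), 444--450.

\bibitem{Fan10}
X. Fang, \emph{Quantum groups, q-Boson algebras and quantized Weyl algebras}. Internat. J. Math. \textbf{22} (2011), 675--694.

\bibitem{Fry15}
S. Fryer, \emph{The prime spectrum of quantum $SL_3$ and the Poisson-prime spectrum of its semi-classical limit}. arXiv:1505.06627.

\bibitem{Goo06}
K. R. Goodearl, \emph{A Dixmier--Moeglin equivalence for Poisson algebras with torus actions}. Contemp. Math. \textbf{419} (2006), 131--154.

\bibitem{Goo10}
K. R. Goodearl, \emph{Semiclassical limits of quantized coordinate rings}. In: Advances in Ring Theory, Birkh\"auser, 2010, 165--204. arXiv:0812.1612.

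\bibitem{GLa20}
K. R. Goodearl, S. Launois, \emph{Catenarity in quantum nilpotent algebras}. Proc. Amer. Math. Soc. Ser. B \textbf{7} (2020), 202--214.

\bibitem{GL00}
K. R. Goodearl, E. S. Letzter, \emph{The Dixmier--Moeglin equivalence in quantum coordinate rings and quantized Weyl algebras}. Trans. Amer. Math. Soc. \textbf{352} (2000), 1381--1403.

\bibitem{GL09}
K. R. Goodearl, E. S. Letzter, \emph{Semiclassical limits of quantum affine spaces}. arXiv:0708.1091.

\bibitem{GY16}
K. R. Goodearl, M. T. Yakimov, \emph{From quantum Ore extensions to quantum tori via noncommutative UFDs}. Adv. Math. \textbf{300} (2016), 672--716.

\bibitem{GHK15}
M. Gross, P. Hacking, S. Keel, \emph{Birational geometry of cluster algebras}. Algebr. Geom. \textbf{2} (2015), 137--175.

\bibitem{HS13}
I. Heckenberger, H.-J. Schneider, \emph{Right coideal subalgebras of Nichols algebras and the Duflo order on the Weyl groupoid}. Israel J. Math. \textbf{197} (2013), 139--187.

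\bibitem{HL93}
T. J. Hodges, T. Levasseur, \emph{Primitive ideals of $\mathbf{C}_q[SL(3)]$}. Comm. Math. Phys. \textbf{156} (1993), 581--605.

\bibitem{Kas91}
M. Kashiwara, \emph{On crystal bases of the q-analogue of universal enveloping algebras}. Duke Math. J. \textbf{63} (1991), 465--516.

\bibitem{LL14}
S. Launois, C. Lecoutre, \emph{Poisson deleting derivations algorithm and Poisson spectrum}. arXiv:1409.4604.

\bibitem{LLR06}
S. Launois, T. H. Lenagan, L. Rigal, \emph{Quantum unique factorisation domains}. J. London Math. Soc. (2) \textbf{74} (2006), 321--340.

\bibitem{Mas09}
A. Masuoka, \emph{Generalized q-Boson algebras and their integrable modules}. J. Algebra \textbf{322} (2009), 2199--2219.

\bibitem{MR87}
J. C. McConnell, J. C. Robson, \emph{Noncommutative Noetherian rings}. Wiley, 1987.

\bibitem{Nak04}
T. Nakashima, \emph{Extremal projectors of q-Boson algebras}. Comm. Math. Phys. \textbf{244} (2004), 285--296.

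\bibitem{Oh15}
S.-Q. Oh, \emph{A natural map from a quantized space onto its semiclassical limit and a multi-parameter Poisson Weyl algebra}. arXiv:1511.00802.

\end{thebibliography}
\end{document}
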